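\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{observation}{Observation}
\newcommand{\R}{\mathbb R}
\newcommand{\mS}{\mathcal S}
\newcommand{\mC}{\mathcal C}
\newcommand{\mF}{\mathcal F}
\newcommand{\mG}{\mathcal G}
\newcommand{\mK}{\mathcal K}
\newcommand{\mM}{\mathcal M}
\newcommand{\mX}{\mathcal X}
\newcommand{\g}{\gamma}
\newcommand{\lm}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\gr}{\nabla}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Im}{\operatorname{Im}}

\title{Overhang and pinch-off of steady periodic\\ interfacial gravity waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

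\begin{abstract}
\noindent We consider steady periodic gravity waves on the interface between two infinitely deep irrotational fluids, without surface tension. Computations begun in the 1980s indicate that these waves overhang and finally touch themselves. We prove that this happens for every density ratio: the branch that leaves the flat interface contains overhanging waves, and along it a drop of one fluid is pinched off. The main tool is a two-fluid version of Zygmund's theorem on conjugate functions.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

A heavy perfect fluid lies under a lighter one, and a periodic wave of permanent form travels along their interface. Both flows are two-dimensional and irrotational, and gravity is the only restoring force. When the upper fluid is absent, the classical family of Stokes waves consists of graphs and ends in a wave with a sharp crest. An upper fluid cannot turn such a corner at finite speed, so the family must end in some other way. Our purpose is to find out how.

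\medskip

Holyer \cite{Ho} computed interfacial waves up to the appearance of a vertical tangent. Saffman and Yuen \cite{SY} conjectured that the waves are limited by their geometry, and Meiron and Saffman \cite{MS} found overhanging profiles numerically. Later studies \cite{GP,TV,MaS} point to a mushroom-shaped wave whose stem closes. On the rigorous side, Sun \cite{Sun} obtained a global branch of periodic graphs, along which either a parameter or a H\"older norm is unbounded, and Amick and Turner \cite{AT} gave a global theory of solitary waves in a channel. For fronts in a channel, Chen, Walsh and Wheeler \cite{CWW} proved that a vertical tangent develops in the limit along a branch of graphs. Global branches of general curves have been constructed with surface tension \cite{ASW}, and for one fluid with constant vorticity \cite{CSV}. In the latter setting overhanging waves are known to exist \cite{HW,DPMW,CH}. To our knowledge, neither the existence of an overhanging irrotational interfacial gravity wave nor the self-contact at the end of the branch has been proved.

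\medskip

In this paper we prove both, with no restriction on the densities or on the ratio of the two currents. Our starting point is the way in which Baldi and Toland \cite{BT} obtained compactness for large hydroelastic waves: a bound on the \emph{direction} of the flow is converted, through Zygmund's theorem, into a bound on its \emph{speed}.

\subsection{The physical problem}

The signs $+$ and $-$ refer to the upper and lower fluids, whose densities satisfy $\rho_->\rho_+>0$. In a frame moving with the wave, the interface $\mS$ is a smooth simple curve in the plane of $z=X+iY$, invariant under $z\mapsto z+2\pi$. It separates the fluid domains $D_+$ and $D_-$. The velocities far from $\mS$ are $(cU_\pm,0)$, where $U_\pm\ne0$ are given and $c>0$ is unknown. The case $U_+=U_-$ is that of a wave running into fluid at rest. The stream functions are $2\pi$-periodic in $X$ and satisfy
\begin{subequations}\label{phys}
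\begin{gather}
\Delta\Psi_\pm=0\ \text{ in }D_\pm,\qquad \Psi_\pm=0\ \text{ on }\mS,\qquad \Psi_\pm-cU_\pm Y\ \text{ bounded},\\
\rho_+|\gr\Psi_+|^2-\rho_-|\gr\Psi_-|^2=2g(\rho_--\rho_+)Y+\text{const.}\quad\text{on }\mS .
\end{gather}
\end{subequations}

Let $z(s)=X(s)+iY(s)$ be the arclength parametrization, with $z(s+2L)=z(s)+2\pi$. A solution is a \emph{monotone wave} if
\[
z(-s)=-\overline{z(s)},\qquad Y'(s)<0\quad\text{for }0<s<L .
\]
Since $\mS$ is simple and symmetric, $0<X(s)<\pi$ for $0<s<L$. We write $H=Y(0)$ and $h=Y(L)$ for the levels of the crest and the trough, and $a=H-h$ for the height. The wave \emph{overhangs} if $X'(s)<0$ somewhere.

For $0<s<L$, the horizontal chord from $z(-s)$ to $z(s)$ cuts off a bounded region of the lower fluid. The chord from $z(s)$ to $z(2L-s)$ cuts off one of the upper fluid. A sequence of monotone waves \emph{pinches} if each wave has such a chord, chosen so that the lengths tend to zero while the areas cut off stay above a positive constant. We call these regions \emph{drops}.

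\subsection{Main result and methods}

\begin{theorem}\label{thm:phys}
Let $g>0$, $\rho_->\rho_+>0$ and $U_\pm\neq0$.

\emph{(Existence).} A path-connected family of monotone waves bifurcates from the flat interface at
\[
c^2=\frac{g(\rho_--\rho_+)}{\rho_+U_+^2+\rho_-U_-^2},
\]
and contains overhanging waves.

\emph{(Pinch-off).} The family contains a sequence that pinches. The kinetic energy of the drops, relative to the wave, tends to zero.

\emph{(Compactness).} On the set of all monotone waves, the height, $c$, $1/c$ and the fluid velocity are bounded. Every sequence of monotone waves has a subsequence that either pinches or, after vertical translations, converges smoothly to a solution of \eqref{phys}.
\end{theorem}

In \cite{BT}, an energy comparison keeps the oscillation of the slope angle below $\pi$, and Zygmund's theorem \cite{Zyg} then bounds the derivative of the conformal map in $L^p$ for some $p>1$. Here the angle is kept in $(-\pi,\pi)$ by the maximum principle, a fact noted by Maklakov and Sharipov \cite{MaS}. Applied to each fluid separately, Zygmund's theorem then gives only $p<1/2$.

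We therefore apply the idea to both fluids at once. The flow angle and the pressure are continuous across $\mS$. Where the speed is large, the logarithm of a modified pressure is almost conjugate to the angle. Together with the isoperimetric inequality, this gives a Harnack inequality for the speed which does not depend on the shape of $\mS$ (Section \ref{sec:est}).

Away from pinching, the remaining threat to compactness is a point where both fluids come to rest. Near such a point the flow would consist of three sectors in which the two fluids alternate, which is impossible (Section \ref{sec:comp}). Finally, the conformal parametrization and a Riemann--Hilbert argument from \cite{BT} make the problem Fredholm, and a parity argument shows that the branch is not compact (Section \ref{sec:RH}).

\begin{remark}
The computations in \cite{MaS} also suggest that the drop rests on a corner of $120^\circ$. We do not prove this, and we do not decide which fluid forms the drop.
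\end{remark}

\section{The flow angle}

\subsection{The mathematical formulation}

Put $\psi=\operatorname{sign}(U_\pm)\sqrt{\rho_\pm}\,\Psi_\pm/c$ in $D_\pm$, and
\[
\g_\pm=\sqrt{\rho_\pm}\,|U_\pm|,\qquad \lm=\frac{g(\rho_--\rho_+)}{c^2},\qquad W=\psi_Y+i\psi_X,\qquad A=|W|^2 .
\]
Then $\psi$ is continuous, vanishes on $\mS$ and is harmonic elsewhere, and $\psi-\g_\pm Y$ is bounded in $D_\pm$. With subscripts denoting one-sided values,
\begin{equation}\label{bern0}
A_+-A_-=2\lm Y+\text{const.}\quad\text{on }\mS .
\end{equation}
From now on $\g_\pm>0$ are fixed and $\lm$ is a real parameter. The change $(X,Y,\psi)\mapsto(\pi-X,-Y,-\psi)$ exchanges the two fluids, and exchanges crests with troughs. So each statement about crests has a counterpart for troughs.

Let $Z_\pm$ map the upper and lower half-planes conformally onto $D_\pm$, with $Z_\pm(\zeta+2\pi)=Z_\pm(\zeta)+2\pi$ and $Z_\pm(0)=z(0)$. Then
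\[
\psi\circ Z_\pm=\g_\pm\Im\zeta,\qquad W\circ Z_\pm=\g_\pm/Z_\pm' .
\]
Hence $W$ is holomorphic in $D_\pm$, has no zeros in $\overline{D_\pm}$, and tends exponentially to $\g_\pm$ at infinity. Up to a vertical translation, $Z_-$ has boundary values
\begin{equation}\label{zw}
z_w(x)=x+\mC w(x)+iw(x),
\end{equation}
where $w$ is even and $2\pi$-periodic with zero mean, and $\mC$ is the periodic Hilbert transform. We recall that
\begin{equation}\label{hilb}
\mC f'(x)=\frac1{4\pi}\,\mathrm{pv}\!\int_{-\pi}^{\pi}\frac{f(x)-f(t)}{\sin^2\frac12(x-t)}\,dt .
\end{equation}

Write $W=|W|e^{i\vt}$, with $\vt\to0$ as $Y\to\pm\infty$, and let
\[
\Gamma=\{z(s):0<s<L\},\qquad \Pi=\{0<X<\pi\}.
\]
By symmetry, $\vt$ is odd in $X$ and vanishes on $\partial\Pi$. On either side of $\mS$ we have $z'=e^{-i\vt}$, so $\vt$ is continuous across $\mS$. For a monotone wave $0<\vt<\pi$ on $\Gamma$, and the maximum principle gives
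\begin{equation}\label{angle}
0<\vt<\pi\ \text{ and }\ \psi_X>0\ \text{ in }\Pi,\qquad |\vt|<\pi\ \text{ everywhere}.
\end{equation}

With $\gr^\perp\vt=(\vt_Y,-\vt_X)$, the Cauchy--Riemann equations give
\begin{equation}\label{CR}
\gr A=2A\gr^\perp\vt,\qquad |W'|^2=A|\gr\vt|^2,\qquad \dv(A\gr\vt)=0\qquad\text{in }D_\pm .
\end{equation}
(The last equation was exploited for smooth flows in \cite{HN}.) Let $n$ be the unit normal pointing into $D_+$. Differentiating \eqref{bern0} along $\mS$, we obtain
\begin{equation}\label{trans}
A_-\partial_n\vt_--A_+\partial_n\vt_+=\lm\sin\vt\quad\text{on }\mS .
\end{equation}
Thus, for Lipschitz $\phi$ with compact support,
\begin{equation}\label{weak}
\iint A\gr\vt\cdot\gr\phi=\lm\int_\mS\phi\sin\vt\,ds .
\end{equation}
By exponential decay we may take $\phi=\vt$ in $\Pi$ and $\phi=0$ elsewhere:
\begin{equation}\label{energy}
\iint_\Pi|W'|^2=\lm\int_\Gamma\vt\sin\vt\,ds .
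\end{equation}
For a monotone wave this shows that $\lm>0$, and that the left side is at most $\pi\lm a$.

In Sections \ref{sec:est} and \ref{sec:comp} we choose the origin of $Y$ so that the constant in \eqref{bern0} is zero. With $q:=|W_+|+|W_-|$, we then have
\begin{equation}\label{bern}
A_+-A_-=2\lm Y,\qquad \big||W_+|-|W_-|\big|\le\sqrt{2\lm|Y|}\le q\qquad\text{on }\mS .
\end{equation}
Let $\chi$ be the characteristic function of $D_-$. The function $P:=A+2\lm Y\chi$ is continuous across $\mS$, hence locally Lipschitz, and
\begin{equation}\label{P}
\gr P=2A\gr^\perp\vt+(0,2\lm\chi)\quad\text{a.e.}
\end{equation}

\subsection{The theorem in the scaled setting}

\begin{theorem}\label{thm:all}
Let $\g_+,\g_->0$ and $\lm_1=\g_+^2+\g_-^2$.

(a) \emph{(Bounds).} There is $C=C(\g_+,\g_-)$ such that every monotone wave satisfies
\[
a\le C,\qquad C^{-1}\le\lm\le C,\qquad |\gr\psi|\le C .
\]

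(b) \emph{(Compactness).} Every sequence $(\lm_n,w_n)$ of monotone waves has a subsequence that either pinches or converges in $\R\times C^k$, for all $k$, to a solution $(\lm,w)$ with $z_w$ injective and $z_w'\neq0$.

(c) \emph{(Global branch).} There is a path-connected set, consisting of $(\lm_1,0)$ and of monotone waves, which contains a sequence that pinches.
\end{theorem}

Theorem \ref{thm:phys} follows. Indeed, if a wave does not overhang, a chord of length $d$ cuts off an area at most $ad$. So all but finitely many waves of a pinching sequence overhang. Also $|\psi|\le Cd$ on the chord, and Green's formula bounds the integral of $|\gr\psi|^2$ over the drop by $Cd^2$.

\section{A priori estimates}\label{sec:est}

Here we prove part ($a$) of Theorem \ref{thm:all}. All waves are monotone. Unless stated otherwise, $C$ denotes various positive constants depending only on $\g_\pm$.

\subsection{Three preliminary observations}

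\begin{observation}
The measures $d\omega_\pm=\g_\pm^{-1}|W_\pm|\,ds$ on $\Gamma$ correspond under $Z_\pm$ to Lebesgue measure on $(0,\pi)$. At the trough $1+\mC w'(\pi)>0$. By \eqref{hilb}, and the counterpart at the crest,
\begin{equation}\label{mom}
\int_\Gamma(Y-h)\,d\omega_-\le2\pi,\qquad\int_\Gamma(H-Y)\,d\omega_+\le2\pi .
\end{equation}
Fourier series in the half-planes show that, for $f=\vt$ and for $f=W-\g_\pm$,
\begin{equation}\label{poinc}
\int_\Gamma|f|^2d\omega_\pm\le\iint_{\Pi\cap D_\pm}|\gr f|^2 .
\end{equation}
The maximum principle gives
\begin{equation}\label{comp}
\g_\pm(Y-h)\ge\psi\ge\g_\pm(Y-H)\quad\text{in }D_\pm .
\end{equation}
\end{observation}

\begin{observation}
Let $\eta$ be Lipschitz with compact support. Integrating $\eta^2\psi\Delta\psi=0$ by parts in $D_\pm$, and taking $\phi=\eta^2\vt$ in \eqref{weak}, we find
\begin{align}
\iint\eta^2A&\le4\iint\psi^2|\gr\eta|^2,\label{cac0}\\
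\iint\eta^2|W'|^2&\le4\pi^2\iint A|\gr\eta|^2+2\pi\lm\int_\mS\eta^2|dY| .\label{cac1}
\end{align}
If $\eta$ is supported in $\Pi$, we may take $\phi=\eta^2/\vt$. Since $\gr\vt\cdot\gr\phi\le|\gr\eta|^2$ and $\sin\vt\ge\vt\cos\vt$,
\begin{equation}\label{hardy}
\lm\int_\Gamma\eta^2\,dX\le\iint A|\gr\eta|^2 .
\end{equation}
\end{observation}

\begin{observation}\label{obs:sch}
Fix $\alpha\in(0,1)$ and $k\geq1$. Let $\Sigma$ be a $C^{k,\alpha}$ graph through the centre of a disc $B_{2r}$. Let $v$ be continuous, harmonic off $\Sigma$ and $C^{1,\alpha}$ up to $\Sigma$ from each side, with
\[
b_-\partial_nv_--b_+\partial_nv_+=f,\qquad b_\pm\ge0,\quad b_++b_-=1,\quad b_\pm,f\in C^{k-1,\alpha}(\Sigma).
\]
Then, on each side of $\Sigma$ in $B_r$,
\[
\|v_\pm\|_{C^{k,\alpha}}\le K\big(\|v\|_\infty+\|f\|_{C^{k-1,\alpha}}\big).
\]
Here $K$ depends on $k,\alpha,r$ and the norms of $\Sigma$ and $b_\pm$, but not on a lower bound for $b_+$ or $b_-$.

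To see this, let $\Sigma$ be the $X$-axis and let $b_\pm$ be constant. Then $v_+(X,Y)-v_-(X,-Y)$ vanishes on $\Sigma$, and $b_+v_+(X,Y)+b_-v_-(X,-Y)$ has normal derivative $-f$. Both $v_\pm$ are combinations of these two functions with coefficients in $[-1,1]$. The general case follows from the Schauder theory of the Dirichlet and Neumann problems, by flattening $\Sigma$ and freezing coefficients (in divergence form when $k=1$).

We apply this to \eqref{trans}, divided by $A_++A_-$. Where $q$ is bounded below, it gives the implications
\begin{equation}\label{boot}
\mS\in C^{k,\alpha}\ \Rightarrow\ A_\pm\in C^{k-1,\alpha}\ \Rightarrow\ \vt_\pm\in C^{k,\alpha}\ \Rightarrow\ \mS\in C^{k+1,\alpha},
\end{equation}
with local estimates.
\end{observation}

\subsection{A two-fluid version of Zygmund's theorem}

Zygmund's theorem controls the exponential of a function whose conjugate is bounded. In the next result \eqref{P} takes the place of the Cauchy--Riemann equations.

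\begin{proposition}\label{prop:Z}
There is an absolute constant $C$ such that, for every disc $B_r$ with centre $X_0+iY_0$,
\[
\sup_{B_r}A\le C\Big(\inf_{B_r}A+\lm|Y_0|+\lm r\Big).
\]
\end{proposition}

\begin{proof}
Let $t=4\lm(|Y_0|+4r)$, so that $|P-A|\le t/2$ in $B_{4r}$. Put
\[
f=\log\max\{P/t,1\}.
\]
Where $P>t$, \eqref{P} reads $\gr f=\sigma\gr^\perp\vt+b$, with $1\le\sigma=2A/P\le3$ and $|b|\le1/(8r)$. Hence $\gr f\cdot\gr^\perp\vt\ge\frac16|\gr f|^2-\frac12|b|^2$ there. Elsewhere $\gr f=0$ almost everywhere. Therefore
\begin{equation}\label{qc}
|\gr f|^2\le6\,\gr f\cdot\gr^\perp\vt+r^{-2}\quad\text{a.e. in }B_{4r}.
\end{equation}

Take $0\le\eta\le1$ supported in $B_{4r}$, with $\eta=1$ on $B_{2r}$ and $|\gr\eta|\le1/r$. Because $|\vt|<\pi$,
\[
\iint\eta^2\,\gr f\cdot\gr^\perp\vt=\iint\vt\,\gr(\eta^2)\cdot\gr^\perp f\le C\|\eta\gr f\|_{L^2}.
\]
With \eqref{qc} this gives $\iint_{B_{2r}}|\gr f|^2\le C$. So there is $R\in(r,2r)$ such that the oscillation of $f$ on $\partial B_R$ is at most $C$.

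We pass to the interior by Stampacchia's truncation method. For $k\ge k_0:=\max_{\partial B_R}f$, let $v=\max\{f-k,0\}$ in $B_R$. Let $\mu(k)$ be the area of $\{v>0\}$, and let $I(k)=\iint v$. Since $v$ vanishes on $\partial B_R$, we have $\iint\gr v\cdot\gr^\perp\vt=0$, and \eqref{qc} yields $\iint|\gr v|^2\le\mu/r^2$. The isoperimetric inequality, in the form $\|v\|_{L^2}\le\|\gr v\|_{L^1}$, now gives
\[
I\le\mu^{1/2}\|\gr v\|_{L^1}\le\mu^{3/2}/r .
\]
As $I'=-\mu$, it follows that $(I^{1/3})'\le-\frac13r^{2/3}$ while $I>0$. Also $I(k_0)^{1/3}\le Cr^{2/3}$. Hence $f\le k_0+C$ in $B_R$.

The same argument applies to the pair $(-f,-\vt)$, which also satisfies \eqref{qc}. Thus the oscillation of $f$ in $B_R$ is at most $C$. Since $te^f=\max\{P,t\}$ is comparable to $A+t$, the result follows.
\end{proof}

Let $z_0=X_0+iY_0\in\mS$. By \eqref{bern} and the proposition,
\begin{equation}\label{harn}
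A(z)\le C\big(q(z_0)^2+\lm|z-z_0|\big)\quad\text{for all }z .
\end{equation}
If $r>H-Y_0$, then $\psi(z_0+2ir)\ge\g_+r$ by \eqref{comp}. So $\sup|W|\ge\g_+/2$ on the segment from $z_0$ to $z_0+2ir$. Arguing likewise at the trough, we deduce from \eqref{harn} that
\begin{equation}\label{crest}
q(z_0)^2+\lm\min\{H-Y_0,\ Y_0-h\}\ge C^{-1}.
\end{equation}

\subsection{Bounds for the height, the parameter and the velocity}

\emph{The height.} Let $M=\max_\mS\sqrt{2\lm|Y|}$, so that $\lm a\le M^2$. Divide $\Gamma$ into lower, middle and upper parts by trisecting $[h,H]$. By \eqref{mom}, $\omega_-$ has mass at most $6\pi/a$ outside the lower part, and $\omega_+$ has mass at most $6\pi/a$ outside the upper part. Integrating \eqref{bern} over the middle part gives
\[
aM\le C\int_{\rm middle}\sqrt{2\lm|Y|}\,|dY|\le C\int_{\rm middle}q\,ds\le C/a .
\]
Then \eqref{energy} and \eqref{poinc} yield $\int_\Gamma|W_--\g_-|^2d\omega_-\le Ca^{-4}$.

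If $a$ is large, the lower part therefore contains a set $E$ with $\omega_-(E)\ge\pi/2$ on which $|W_-|\ge\g_-/2\ge2M$. By \eqref{bern}, $|W_+|\ge|W_-|/2$ on $E$. Hence
\[
\pi\g_-/4\le\g_+\omega_+(E)\le6\pi\g_+/a .
\]
This proves that $a\le C$.

\medskip

\emph{The upper bound for $\lm$.} By \eqref{comp} and \eqref{cac0}, the integral of $A$ over one period of $\{h-1<Y<H+1\}$ is at most $C$. In \eqref{hardy} take $\eta=\eta_1(X)\eta_2(Y)$. Here $\eta_1\ne0$ is a fixed function supported in $(0,\pi)$, and $\eta_2$ equals $1$ on $[h,H]$ and falls linearly to $0$ at $h-1$ and $H+1$. The left side is $\lm\int_0^\pi\eta_1^2\,dX$, so $\lm\le C$.

\medskip

\emph{The velocity.} We have
\begin{equation}\label{flux}
\int_\Gamma q\,ds=\pi(\g_++\g_-)
\end{equation}
and $L\ge\pi$. So $q\le\g_++\g_-$ at some point of $\Gamma$. By \eqref{harn}, $A_\pm\le C$ on $\mS$, and by the maximum principle $A\le C$ everywhere.

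\medskip

\emph{The lower bound for $\lm$.} If $\lm$ is small, \eqref{crest} gives $q\ge C^{-1}$ on $\mS$. Since $A_+-A_-$ varies by at most $2\lm a$, one of the two fluids has $|W|\ge C^{-1}$ on the whole of $\mS$. As $W$ has no zeros, this holds throughout that fluid. Applying \eqref{poinc} there, and then \eqref{energy}, we get
\[
\int_\Gamma\vt^2ds\le C\iint_\Pi A|\gr\vt|^2\le C\lm\int_\Gamma\vt^2ds .
\]
Hence $\lm\ge C^{-1}$. Part ($a$) of Theorem \ref{thm:all} is proved. By \eqref{bern}, we also have $|Y|\le C$ on $\mS$.

\section{Compactness and regularity}\label{sec:comp}

We turn to part ($b$). In \eqref{cac1} take the logarithmic cut-off between concentric discs $B_r$ and $B_{\sqrt r}$, where $r\le1/2$. By monotonicity, the integral of $|dY|$ over $\mS\cap B_{\sqrt r}$ is at most $4\sqrt r$. Therefore
\begin{equation}\label{small}
\iint_{B_r}|W'|^2\le\frac{C}{\log(1/r)} .
\end{equation}

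\subsection{Arcs and necks}

\begin{lemma}\label{lem:arc}
For every $\delta>0$ there is $\ell>0$, independent of the wave, such that $q(z(s_0))\ge\delta$ implies
\[
|z(s)-z(s')|\ge\tfrac12|s-s'|\quad\text{for }s,s'\in[s_0-\ell,s_0+\ell].
\]
\end{lemma}

\begin{proof}
In this proof constants may depend on $\delta$. By symmetry we may assume $Y(s_0)\ge0$. From \eqref{harn}, with $z=z(s_0)$ and $z_0=z(s)$, we see that $q\ge C^{-1}$ on an arc of fixed length centred at $z(s_0)$. Since $A_+\ge A_--2\lm|s-s_0|$, we have $|W_+|\ge C^{-1}$ on a shorter arc of fixed length. On that arc, $ds$ is comparable to $dx$, where $z=Z_+(x)$.

The boundary values of $\log|Z_+'|=\log(\g_+/|W_+|)$ have zero mean and are bounded below. So they are bounded in $L^1$ over a period. They are also bounded on the interval corresponding to our arc. By Poisson's formula, $|Z_+'|\le C$ in a half-disc of fixed radius centred at $Z_+^{-1}(z(s_0))$.

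Let $J$ be the interval corresponding to $[s,s']$. For small $\ell$, $Z_+$ maps the square with base $J$ into a disc of radius $C\ell$. The trace inequality on that square, conformal invariance and \eqref{small} give a number $m=|m|e$, with $|e|=1$, such that
\[
\frac1{|J|}\int_J|W_+\circ Z_+-m|\,dx\le\frac{C}{\sqrt{\log(1/\ell)}} .
\]
Now $|\overline{z'}-e|=|e^{i\vt}-e|\le2|W_+-m|/|W_+|$. So for small $\ell$ the mean of $|\overline{z'}-e|$ over $[s,s']$ is at most $1/2$, which proves the lemma.
\end{proof}

By \eqref{crest}, there are $h_0>0$ and $\ell_0\in(0,1)$ such that the lemma applies, with $\ell=\ell_0$, at every point whose height is within $h_0$ of $H$ or $h$. Applied to $z(s)$ and $z(-s)$, it gives
\begin{equation}\label{cap}
X(s)\ge s/2\quad\text{for }0\le s\le\ell_0 .
\end{equation}

For the rest of this section we consider a sequence of monotone waves, \emph{no subsequence of which pinches}. We pass to subsequences without changing notation.

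\begin{lemma}\label{lem:neck}
For each $\e\in(0,1)$ there is $d>0$ such that, for all $n$, $X_n\ge d$ on $[\e,L_n]$ and $X_n\le\pi-d$ on $[0,L_n-\e]$.
\end{lemma}

\begin{proof}
It suffices to prove the first inequality. Suppose that $s_n\ge\e$ and $X_n(s_n)\to0$. As there is no pinching, the areas $\mathcal A_n=2\int_0^{s_n}X_n|dY_n|$ tend to zero. By \eqref{cap}, for large $n$ there is a first $t_n\in(\ell_0,s_n)$ with $X_n(t_n)=\ell_0/4$. For $0<\tau<\ell_0/2$ we have $X_n\ge\tau/2$ on $[\tau,t_n]$, and so
\[
H_n-Y_n(t_n)\le\tau+\mathcal A_n/\tau .
\]
Thus $H_n-Y_n(t_n)\to0$.

Let $\sigma_n$ maximize $X_n$ on $[0,t_n]$. Since $X_n(\sigma_n)\ge\ell_0/2$, the point $\sigma_n$ is at distance at least $\ell_0/4$ from both $0$ and $t_n$. By Lemma \ref{lem:arc}, a subsequence of the arcs $z_n(\sigma_n+s)$, $|s|\le\ell_0/4$, converges to an injective arc. That arc is horizontal, yet its abscissa has a maximum at $s=0$. This is a contradiction.
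\end{proof}

By part ($a$), we may assume that $\lm_n\to\lm>0$, that $\psi_n\to\psi$ locally uniformly, and that $\mS_n$ converges to a closed set $\mS_\infty$ in the Hausdorff distance.

\begin{lemma}\label{lem:alive}
The function $\psi$ is harmonic and has no zeros in $\Pi\setminus\mS_\infty$.
\end{lemma}

\begin{proof}
Let $B$ be a disc with centre $X_0+iY_0$ and radius $\e<1$, whose closure lies in $\Pi\setminus\mS_\infty$. By symmetry, we may suppose that $\psi_n<0$ in $B$ along a subsequence. By \eqref{angle} and evenness, $\psi_n<0$ in the convex hull of $B$ and its reflection in $X=0$. In particular $H_n\ge Y_0+\e$. Lemma \ref{lem:neck} then shows that $\psi_n<0$ in $\{|X|<d,\ Y<Y_0\}$.

The union of these two sets is open, connected and independent of $n$. In it $\psi$ is harmonic and non-positive, and by \eqref{comp} it is not identically zero. So $\psi<0$ there.
\end{proof}

\subsection{The two fluids do not stagnate together}

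Points of double stagnation are also the obstacle in \cite{CWW}. The identity in Step 1 below is a two-fluid form of the monotonicity formula of V\u arv\u aruc\u a and Weiss \cite{VW}.

\begin{proposition}\label{prop:stag}
$\inf_n\min_{\mS_n}q_n>0$.
\end{proposition}

\begin{proof}
Suppose that $p_n\in\overline{\Gamma}_n$, $q_n(p_n)\to0$ and $p_n\to p$. By \eqref{bern}, $p$ lies on $Y=0$. By \eqref{crest}, the height of $p_n$ stays away from $H_n$ and $h_n$, so $p\in\Pi$ by Lemma \ref{lem:neck}. We translate horizontally so that $p=0$. Then $\partial_X\psi_n>0$ in a fixed neighbourhood of $0$. By \eqref{harn},
\begin{equation}\label{growth}
A_n(z)\le C|z|+o(1),\qquad|\psi_n(z)|\le C|z|^{3/2}+o(1)
\end{equation}
as $n\to\infty$, uniformly on bounded sets.

\medskip

\emph{Step 1: blow-up limits are homogeneous.} For a single wave, write $\dot\psi=\mathbf x\cdot\gr\psi-\frac32\psi$, where $\mathbf x=(X,Y)$, and put
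\[
\mathbf V=(A-2\lm Y\chi)\,\mathbf x-2\dot\psi\,\gr\psi,\qquad
\mathbf U=\frac{\mathbf V}{|z|^3}-\frac92\,\frac{\psi^2\,\mathbf x}{|z|^5}.
\]
In $D_\pm$ one computes $\dv\mathbf V=3(A-2\lm Y\chi)$ and $\dv(|z|^{-5}\psi^2\mathbf x)=2|z|^{-5}\psi\dot\psi$. On both sides of $\mS$ we have $\mathbf V\cdot n=-P\,\mathbf x\cdot n$. Hence
\[
\dv\mathbf U=6|z|^{-5}\dot\psi^2
\]
in the sense of distributions away from $0$.

By \eqref{growth}, $|\mathbf U_n|\le C/|z|+o(1)$ on each fixed annulus. We test with a cut-off that equals $1$ for $r<|z|<1$ and vanishes unless $r/2<|z|<2$. Letting $n\to\infty$ and then $r\to0$, weak lower semicontinuity shows that the limit $\psi$ satisfies
\[
\iint_{B_1}|z|^{-5}\dot\psi^2<\infty .
\]
The functions $r^{-3/2}\psi(rz)$ are locally equi-Lipschitz. It follows that all their limits as $r\to0$ are homogeneous of degree $3/2$.

\medskip

\emph{Step 2: some limit is not zero.} Otherwise $\psi=o(|z|^{3/2})$. Consider the cone $K=\{Y>|z|/10\}$, and suppose that $\zeta\in K\cap\mS_\infty$ with $|\zeta|=r$. For large $n$, $\mS_n$ has length at least $r/40$ in $B_{r/20}(\zeta)$, and $q_n\ge C^{-1}r^{1/2}$ there by \eqref{bern}. The measure $\Delta|\psi_n|$ is $q_n\,ds$ on $\mS_n$. Testing it with a smooth cut-off at scale $r$, we obtain $r^{3/2}\le C\sup_{B_{2r}}|\psi|$. This is false for small $r$.

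So $K$ does not meet $\mS_\infty$ near $0$. By Lemma \ref{lem:alive}, $|\psi|$ is positive and harmonic in $K$ near $0$. The opening of $K$ exceeds $2\pi/3$. Comparison with the positive homogeneous harmonic function of a slightly narrower cone shows that $|\psi(iy)|$ is at least a positive multiple of $y^\beta$ for small $y>0$, with $\beta<3/2$. This is a contradiction.

\medskip

\emph{Step 3: the signs must alternate.} Let $\psi_0\not\equiv0$ be a limit along $r_k\to0$. Choose $n_k$ so large that the functions
\[
\widetilde\psi_k(z)=r_k^{-3/2}\psi_{n_k}(r_kz)
\]
have locally bounded gradients and converge locally uniformly to $\psi_0$. This scaling preserves \eqref{CR}, \eqref{bern}, \eqref{cac0} and \eqref{cac1}.

The function $\psi_0$ is harmonic where it is not zero, and $\partial_X\psi_0\ge0$. So $\{\psi_0\ne0\}$ consists of at most three sectors $\phi_1<\arg z<\phi_1+2\pi/3$, in each of which
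\[
\psi_0=m|z|^{3/2}\sin\tfrac32(\arg z-\phi_1),\qquad m\ne0 .
\]

Write $Y^\pm=\max\{\pm Y,0\}$. For the rescaled waves define
\[
Q=\max\{A-2\lm Y^\pm,\,0\}\,e^{i\vt}\quad\text{in }D_\pm .
\]
By \eqref{bern}, $Q$ is continuous across the interface. Moreover
\[
|Q|\le A,\qquad|\gr Q|\le3|W||W'|+2\lm .
\]
By \eqref{cac1}, the $Q_k$ are bounded in $H^1_{\rm loc}$, and we may assume that they converge weakly to $Q_0$. In each sector, $Q_0$ is given by the same formula in terms of $\psi_0$, the sign being that of $m$. In the interior of $\{\psi_0=0\}$, \eqref{cac0} shows that $Q_0=0$.

Consider the ray $\arg z=\phi_1$ of one sector. On it
\[
\gr\psi_0=\tfrac32m|z|^{1/2}(-\sin\phi_1,\cos\phi_1),
\]
so $m\sin\phi_1\le0$. Thus $Y^+=0$ on the ray if $m>0$, and $Y^-=0$ if $m<0$. In either case the trace of $Q_0$ from this sector is $|W_0|W_0\ne0$.

Since $Q_0\in H^1_{\rm loc}$, it has the same trace from the other side. So a second sector adjoins the ray, and $\gr\psi_0$ has the same direction on both sides. This means that $\psi_0$ has the opposite sign in the second sector. After three such steps we are back in the first sector with its sign reversed, which is impossible.
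\end{proof}

\subsection{Regularity}

By Proposition \ref{prop:stag} and \eqref{flux}, the lengths $L_n$ are bounded. We may assume that $L_n\to L$ and that $z_n(s)\to z(s)$ locally uniformly. Lemma \ref{lem:arc} now holds at every point with the same $\ell$, so $z$ is locally injective.

If $z(s)=z(s')$ with $0\le s<s'\le L$, then $Y$ is constant on $[s,s']$. Local injectivity makes $X$ strictly monotone there, which is absurd. By Lemma \ref{lem:neck}, $0<X<\pi$ on $(0,L)$. Hence $z$ is injective on $\R$. Together with Lemma \ref{lem:arc} and periodicity, this gives a constant $K_0$ such that
\begin{equation}\label{chord}
|s-s'|\le K_0|z_n(s)-z_n(s')|\quad\text{for all }s,s',n .
\end{equation}

Next we bound the greatest absolute curvature $\kappa_n$ of $\mS_n$. Suppose that $\kappa_n\to\infty$. Magnify the plane by the factor $\kappa_n$ about a point where $\kappa_n$ is attained, and multiply $\psi_n$ by $\kappa_n$. The values of $W$ are unchanged, and $\lm_n$ is replaced by $\lm_n/\kappa_n$ in \eqref{trans}. By \eqref{chord}, in a disc of fixed radius the new interface is a single graph with curvature at most $1$.

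By \eqref{boot} with $k=1$, near the origin $W_\pm$ are bounded in $C^\alpha$ and $\vt_\pm$ in $C^{1,\alpha}$. At the origin $|\gr\vt_\pm|\ge1$, and one of $|W_\pm|$ is bounded below. So $\iint A|\gr\vt|^2$ over a fixed disc is bounded below. This integral is invariant under the scaling, and we have contradicted \eqref{small}.

The curvatures are therefore bounded. By \eqref{chord} and \eqref{boot}, $\mS_n$ and $W_\pm$ are bounded in every $C^k$, and a subsequence converges smoothly to a solution with a simple interface. For that solution $W_-\neq0$ on $\mS$. Since $dx/ds=|W_-|/\g_-$, the functions $w_n$ converge in every $C^k$. Part ($b$) of Theorem \ref{thm:all} is proved.

\section{The global branch: Riemann--Hilbert theory}\label{sec:RH}

It remains to prove part ($c$). Let $\mX$ and $\mathcal Y$ be the spaces of even $2\pi$-periodic functions with zero mean, of class $C^{2,\alpha}$ and $C^{1,\alpha}$ respectively. Let $\mathcal O\subset\mX$ be the open set on which the curve \eqref{zw} is injective and $z_w'\ne0$. For $w\in\mathcal O$, the argument principle shows that $z_w$ extends to a conformal map $Z_-$ of the lower half-plane onto the region below the curve. The curve determines $\psi$, and \eqref{bern0} becomes
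\[
\mF(\lm,w):=\mathcal P\big(A_+\circ z_w-A_-\circ z_w\big)-2\lm w=0,
\]
where $\mathcal P$ subtracts the mean. By \eqref{boot}, all solutions are smooth.

\begin{lemma}\label{lem:fred}
The map $\mF:\R\times\mathcal O\to\mathcal Y$ is real-analytic. At every solution, $\partial_w\mF$ is Fredholm of index zero. Moreover
\begin{equation}\label{lin}
\partial_w\mF(\lm,0)v=2(\lm_1\mC v'-\lm v).
\end{equation}
\end{lemma}

\begin{proof}
We have $A_-\circ z_w=\g_-^2/|z_w'|^2$. For the upper fluid, fix $w_0\in\mathcal O$. Extend $z_w-z_{w_0}$, by a bounded linear operator, to a periodic $C^{2,\alpha}$ vector field on $D_+(w_0)$ that vanishes for large $Y$. For $w$ near $w_0$, the identity plus this field is a diffeomorphism onto $D_+(w)$. The Dirichlet problem for $\psi-\g_+Y$ pulls back to one whose coefficients and data are analytic in $w$. In the variable $e^{iz}$ it is posed on a fixed bounded domain. Analyticity follows from Schauder theory.

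Now let $w$ be a solution. A variation $v\in\mX$ moves the curve by $\mC v+iv$. The normal component of this displacement is
\[
\nu=|z_w'|\,u,\qquad u=\Im\frac{\mC v+iv}{z_w'} .
\]
Recovering $v$ from $u$ is a Riemann--Hilbert problem, which we solve as in \cite{BT}. The quotient extends holomorphically to the lower half-plane and vanishes at infinity, because $Z_-'$ has no zeros. It therefore equals $\mC u+iu$, and $u$ has zero mean. So $v\mapsto u$ is an isomorphism of $\mX$, with inverse $v=\Im\big(z_w'(\mC u+iu)\big)$.

Let $N_\pm$ be the Dirichlet--Neumann operators of $D_\pm$, with outward normals. The variation of $\psi$ is harmonic in $D_\pm$, with boundary values $-|W_\pm|\nu$. Hence, up to a compact operator,
\[
\partial_w\mF(\lm,w)v=2\mathcal PT\nu,\qquad T\nu=\sum_\pm|W_\pm|\,N_\pm\big(|W_\pm|\nu\big).
\]
The omitted terms involve no derivative of $\mC v+iv$, and they reduce to $-2\lm v$ at $w=0$. This gives \eqref{lin}.

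The operator $T$ is a non-negative, self-adjoint, elliptic pseudodifferential operator of order one. So $T+1$ is an isomorphism from $C^{2,\alpha}$ to $C^{1,\alpha}$, and it preserves evenness. Restricting $\nu$ to a hyperplane lowers the index by one, and composing with $\mathcal P$ raises it by one.
\end{proof}

\begin{lemma}\label{lem:nodal}
Let $\mF(\lm,w)=0$, $w\ne0$ and $0\le\vt\le\pi$ on $\Gamma$. Then $w'<0$ on $(0,\pi)$ and $w''(0)<0<w''(\pi)$.
\end{lemma}

\begin{proof}
By the maximum principle, $0<\vt<\pi$ in $\Pi\setminus\Gamma$. Suppose that $\vt$ equals $0$ or $\pi$ at a point of $\Gamma$. By Hopf's lemma, $\partial_n\vt_-$ and $-\partial_n\vt_+$ are non-zero there and have the same sign. This contradicts \eqref{trans}. So $w'<0$ on $(0,\pi)$.

Suppose that $d\vt/ds=0$ at the crest. Then $f=\vt\circ Z_\pm$ is odd, positive on $(0,\pi)$, and $O(x^3)$ at $0$. By \eqref{hilb} and an integration by parts,
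\[
(\mC f')'(0)=-\frac1{4\pi}\int_{-\pi}^\pi f(t)\,\frac{\cos(t/2)}{\sin^3(t/2)}\,dt<0 .
\]
Now $N_\pm\vt=\mC f'/|Z_\pm'|$, which vanishes at the crest. So the left side of \eqref{trans}, which is $A_-N_-\vt+A_+N_+\vt$, has a negative derivative there. The right side has derivative zero, a contradiction. Thus $w''(0)<0$, and similarly $w''(\pi)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all} (c)]
Write $w=t(\cos x+\varphi)$, with $\varphi\in\mX$ orthogonal to $\cos x$. Every monotone wave has this form with $t>0$. The map
\[
\mG(t,\lm,\varphi)=t^{-1}\mF\big(\lm,t(\cos x+\varphi)\big)
\]
extends analytically to $t=0$. By \eqref{lin}, it vanishes at $p_0=(0,\lm_1,0)$, and $\partial_{(\lm,\varphi)}\mG(p_0)$ is an isomorphism. So its zeros near $p_0$ form a curve parametrized by $t$. For small $t>0$ these are monotone waves.

Let $\mM$ consist of $p_0$ and all monotone waves. By Lemma \ref{lem:nodal}, $\mM$ is open in $\mG^{-1}(0)\cap\{t\ge0\}$. By Lemma \ref{lem:fred}, $\mG$ is Fredholm of index one near $\mM$. The Lyapunov--Schmidt reduction shows that $\mM\setminus\{p_0\}$ is locally homeomorphic to a finite-dimensional real-analytic set. Such sets are locally path-connected \cite{Lo}. So the component $\mK$ of $\mM$ containing $p_0$ is path-connected, and is open and closed in $\mM$.

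Suppose that $\mK$ contains no pinching sequence. We claim that it is compact. By part ($b$), every sequence of waves in $\mK$ has a subsequence converging to a solution $(\lm,w)$. If $w\ne0$, this is a monotone wave by Lemma \ref{lem:nodal}. If $w=0$, then $\partial_w\mF(\lm,0)w_n=o(\|w_n\|)$. By the Fredholm property, a subsequence of $w_n/\|w_n\|$ converges to a non-zero element of the kernel of \eqref{lin}. That element is non-increasing on $(0,\pi)$, so it is a positive multiple of $\cos x$, and $\lm=\lm_1$. Thus the subsequence converges to $p_0$, and the claim is proved.

We finish with Smale's parity argument \cite{Sm}. Smooth Fredholm maps are locally proper, and a proper one has a dense set of regular values. Choose a neighbourhood $\mathcal N$ of $\mK$, open in $\{t\ge0\}$, such that:
\begin{itemize}
\item[($i$)] $\mG$ is Fredholm and proper on $\overline{\mathcal N}$, and its zero set there is $\mK$;
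\item[($ii$)] $\mG$ maps $\mathcal N\cap\{t=0\}$ diffeomorphically onto a neighbourhood of $0$.
\end{itemize}
Let $y$ be a sufficiently small regular value. By ($i$), $\mG^{-1}(y)\cap\mathcal N$ is compact. By ($ii$), it is a one-dimensional manifold with exactly one boundary point. No such manifold exists.

Hence $\mK$ contains a sequence that pinches. This completes the proof of Theorem \ref{thm:all}, and with it that of Theorem \ref{thm:phys}.
\end{proof}

\end{document}
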